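\documentclass[12pt, a4paper]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times, a4wide}

\def \tr {\text{\rm Tr}}
\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \eps {\varepsilon}
\def \vphi {\varphi}
\def \id {{\rm Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Decoupling for quadratic forms of log-concave random vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the thin-shell theorem to moments of all orders, in a form that adapts to the given distribution.
Let $X$ be a centered, log-concave random vector in $\RR^n$ and let $X'$ be an independent copy. For every symmetric matrix $B$ and every $p \geq 1$,
$$ \left\| \langle BX, X \rangle - \EE \langle BX, X \rangle \right\|_p \leq C \left\| \langle BX, X' \rangle \right\|_p, $$
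where $C$ is a universal constant. This is the quadratic counterpart of the optimal concentration conjecture of Lata{\l}a and Wojtaszczyk.
It yields a centered form of Paouris' inequality and a Hanson--Wright inequality for all log-concave vectors.
The conjecture for general Lipschitz functions is not settled here.

\medskip The proof takes place on the weighted manifold of the moment measure. We replace the Hessian of the potential by its symmetric
second difference, and show that the latter obeys a nonlinear curvature condition which is preserved by the heat flow.
\end{abstract}

\section{Introduction}
\label{sec1}

Let $X$ be a log-concave random vector in $\RR^n$. This means that on some affine subspace its law has a density $e^{-V}$ with $V$ convex.
We call $X$ centered if $\EE X = 0$, and isotropic if in addition its covariance matrix is the identity.
Throughout, $X'$ is an independent copy of $X$ and $\| Z \|_p = (\EE |Z|^p)^{1/p}$.

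\medskip The thin-shell theorem bounds the variance of $|X|^2$ by $Cn$ in the isotropic case. It is due to Klartag and Lehec \cite{KL}, and
Chen and Klartag \cite{ChK} found the optimal constant by using moment measures. Letwin \cite{Letwin} extended their bound to all quadratic forms.
Soon afterwards the Kannan--Lov\'asz--Simonovits (KLS) conjecture was proved in \cite{SZ, BKL, BaK},
and E.~Milman \cite{Milman} presented a proof based on moment measures.

\medskip These are $L^2$ theorems. For higher moments, the KLS theorem gives
\begin{equation}
\| f(X) - \EE f(X) \|_p \leq C p \, \big\| \, |\nabla f(X)| \, \big\|_p
\label{eq_kls}
\end{equation}
for isotropic $X$, as if every direction had an exponential tail. When all linear functionals are subgaussian, $p$ may be replaced by $\sqrt{p}$,
by the logarithmic Sobolev inequality of \cite{LSI}. Lata{\l}a and Wojtaszczyk \cite{LW} conjectured much more: that for each symmetric
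log-concave measure and each $p$, concentration is governed by the $p^{th}$ moments of the linear functionals of that very measure. In terms of functions, the prediction is
\begin{equation}
\| f(X) - \EE f(X) \|_p \leq C \sup_{x \in \RR^n} \| \langle \nabla f(x), X \rangle \|_p.
\label{eq_LW}
\end{equation}
The case $p = 2$ is equivalent to the KLS theorem. The conjecture was verified in \cite{LW} for product measures and for $\ell_q^n$-balls, and a general bound
with a dimension-dependent constant appears in Lata{\l}a and Nayar \cite{LN}. Zhang \cite{Zhang} recently proved one of its consequences,
the comparison of weak and strong moments for all norms. That comparison bounds the size of a norm rather than its fluctuations.

\medskip We prove the inequality that (\ref{eq_LW}) suggests for quadratic forms, with the supremum over $x$ replaced by an $L^p$ average.
No symmetry is assumed.

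\begin{theorem}
Let $X$ be a centered, log-concave random vector in $\RR^n$. For any symmetric matrix $B \in \RR^{n \times n}$ and any $p \geq 1$,
$$ \left\| \langle BX, X \rangle - \EE \langle BX, X \rangle \right\|_p \leq C \left\| \langle BX, X' \rangle \right\|_p, $$
where $C$ is a universal constant. Consequently, for any polynomial $f$ of degree at most two,
\begin{equation}
\| f(X) - \EE f(X) \|_p \leq C' \, \| \langle \nabla f(X), X' \rangle \|_p.
\label{eq_poly}
\end{equation}
\label{thm1}
\end{theorem}

Inequalities of this type are classical when the coordinates are independent; see de la Pe\~na and Montgomery-Smith \cite{PM}.
For $p = 2$, Theorem \ref{thm1} is Letwin's inequality, up to the value of the constant. For large $p$ it goes beyond both
(\ref{eq_kls}) and the logarithmic Sobolev inequality. For instance, if $B = \id$ and the coordinates are independent, symmetric exponentials,
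then the decoupled moment has order $\sqrt{np} + p^2$, whereas (\ref{eq_kls}) gives $p \sqrt{n} + p^2$. If $X$ is uniform in a cube,
the decoupled moment stays bounded as $p \to \infty$, which no Euclidean gradient bound detects.

\medskip The example of $|X|^2$ on the Euclidean ball shows that Theorem \ref{thm1} cannot be reversed. After one symmetrization, however, it
determines all moments of all quadratic forms.

\begin{corollary}
In the setting of Theorem \ref{thm1}, let $Z = X - X'$. Then,
$$ \frac{2}{3} \left\| \langle BX, X' \rangle \right\|_p \leq \left\| \langle BZ, Z \rangle - \EE \langle BZ, Z \rangle \right\|_p
\leq C \left\| \langle BX, X' \rangle \right\|_p. $$
\label{cor1}
\end{corollary}

Write $\sigma_p(X) = \sup_{|\theta| = 1} \| \langle \theta, X \rangle \|_p$. Paouris' inequality \cite{Paouris}, in the form given in \cite{ALLOPT}, states that
$\| \, |X| \, \|_p \leq C (\EE |X| + \sigma_p(X))$. Gu\'edon and Milman \cite{GM} interpolated between this inequality and thin-shell bounds, and
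Brazitikos and Milman \cite{BM} recently obtained deviation bounds of optimal order below the mean. Theorem \ref{thm1} has the following consequence.

\begin{corollary}
For any centered, log-concave random vector $X$ and any $p \geq 1$,
\begin{equation}
\left\| \, |X| - (\EE |X|^2)^{1/2} \right\|_p \leq C \s 
\label{eq_paouris}
\end{equation}
where $\s = \sigma_p(X)$. If $X$ is isotropic, then for any symmetric matrix $B$,
\begin{equation}
\left\| \langle BX, X \rangle - \tr B \right\|_p \leq C \left( \s \| B \|_{HS} + \s^2 \| B \|_{op} \right).
\label{eq_HW}
\end{equation}
\label{cor2}
\end{corollary}

For subgaussian $X$, the bound (\ref{eq_HW}) is the Hanson--Wright inequality, which in that case also follows from \cite{LSI} and Adamczak \cite{Adamczak}.

\medskip Let us describe the method. Write $\mu$ for the law of $X$, and let $\psi$ be the convex function whose moment measure is $\mu$ (see Section \ref{sec2}).
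The papers \cite{ChK, Letwin, Milman} study the quadratic form $\langle \nabla^2 \psi(x) w, w \rangle$. A quadratic form cannot describe
the norm $w \mapsto \| \langle w, X \rangle \|_p$, so we work instead with the second difference
\begin{equation}
S(x, w) = \psi(x + w) + \psi(x - w) - 2 \psi(x).
\label{eq_S}
\end{equation}
For a fixed vector $w$, the size of $S(\cdot, w)$ is easily controlled by the moments of $\langle w, X \rangle$. The difficulty is that
we must let $w$ depend on $x$, and then $w$ may point in a direction where $S(x, \cdot)$ is atypically large. Our main technical result says that this cannot happen
once the vector field has been smoothed for a unit of time by the heat semigroup $(P_t)$ of the moment measure.

\begin{theorem}
There is a universal constant $c_0 > 0$ with the following property. Assume that $\mu$ is regular, in the sense of Section \ref{sec2}, and let $p \geq 2$.
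Let $v: \RR^n \to \RR^n$ and $\phi: \RR^n \to [1, \infty)$ be smooth, with bounded first and second derivatives. Suppose that
$$ \| \langle v(y), X \rangle \|_p \leq c_0 \, p \, \phi(y) \qquad \textrm{for all } y \in \RR^n. $$
Then the functions $v_1 = P_1 v$ and $\phi_1 = P_1 \phi$ satisfy
$$ \int_{\RR^n} \phi_1^p \left[ p + S \left( x, \frac{v_1}{\phi_1} \right) \right]^{2p} e^{-\psi(x)} \, dx \leq (4 e^3 p)^{2p} \int_{\RR^n} \phi^p \, d\mu. $$
\label{thm2}
\end{theorem}

The gradient of a quadratic form is an eigenfunction of $P_t$, so it costs nothing to smooth it. This is the reason our argument applies to quadratic
functions. It does not prove (\ref{eq_LW}) in general, nor (\ref{eq_poly}) for polynomials of higher degree; see Example \ref{ex1}.

\medskip Theorem \ref{thm2} may be compared with the ``key inequality'' of \cite{Milman}, which is an $L^2$ bound for $\nabla^2 \psi$ tested on matrix fields.
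The use of second differences in a Monge--Amp\`ere equation goes back to Caffarelli \cite{Caffarelli}, and the first assertion of Lemma \ref{lem_S} is a finite-difference version of
an inequality of Klartag \cite{lc_moment} that was refined in \cite{ChK}. The interpolation in Lemma \ref{lem_mono} is modeled on the semigroup proofs of hypercontractivity (see \cite{BGL}).
The entropy bound in Lemma \ref{lem_coupling} is closely related to Fathi's symmetrized transport inequality \cite{Fathi}.

\medskip Section \ref{sec2} recalls the facts that we need. Section \ref{sec3} contains the calculation with second differences and the proof of Theorem \ref{thm2}.
The remaining results are proved in Section \ref{sec4}. We do not use the thin-shell theorem or the KLS theorem. The letters $C, C', C_0, c_0, \ldots$ denote positive universal constants.

\section{Background on moment measures and their heat flow}
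\label{sec2}

We say that $\mu$ is {\it regular} if it is isotropic, and its density is $e^{-V}$ for a smooth function $V$ on $\RR^n$ with
$\eps \, \id \leq \nabla^2 V \leq \eps^{-1} \id$ for some $\eps > 0$. The number $\eps$ serves only to justify calculations.

\medskip Let $\mu$ be regular. By the theorem of Cordero-Erausquin and Klartag \cite{CK}, there is a convex function $\psi$ such that
$d\nu = e^{-\psi} dx$ is a probability measure and $\nabla \psi$ pushes $\nu$ forward to $\mu$. The function $\psi$ is smooth on $\RR^n$, and its Hessian $H = \nabla^2 \psi$ satisfies
\begin{equation}
\eps \, \id \leq H \leq \eps^{-1} \id;
\label{eq_H}
\end{equation}
see \cite[Proposition 4.4]{FM} and \cite[Section 2]{Milman}. Thus $\nabla \psi$ is a bi-Lipschitz diffeomorphism of $\RR^n$. Its inverse is $\nabla \vphi$, where $\vphi = \psi^*$ is the Legendre transform.
We write $y = \nabla \psi(x)$, and we regard functions of $y$, such as $v$ and $\phi$ above, as functions of $x$. The change of variables formula reads
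\begin{equation}
\log \det H(x) = V(y) - \psi(x).
\label{eq_MA}
\end{equation}
We shall also need the variational property of $\psi$ from \cite[Theorem 8]{CK}: if $\chi$ is convex and $0 < \int e^{-\chi} < \infty$, then
\begin{equation}
\log \int_{\RR^n} e^{-\chi} \leq \int_{\RR^n} (\chi^* - \vphi) \, d\mu.
\label{eq_variational}
\end{equation}

\medskip Equip $\RR^n$ with the Riemannian metric $H$, which is complete by (\ref{eq_H}), and with the measure $\nu$.
The weighted Laplacian is
$$ L u = \tr (H^{-1} \nabla_x^2 u) - \langle \nabla V(y), \nabla_x u \rangle = \tr (H \nabla_y^2 u) - \langle y, \nabla_y u \rangle. $$
We write $D_i$ for the derivative in the direction $H^{-1/2} e_i$, where $e_1, \ldots, e_n$ is the standard basis. These directions form an orthonormal frame for the metric.
The semigroup $P_t = e^{tL}$ acts on vector-valued functions entry by entry. Since $Ly = -y$,
\begin{equation}
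P_t (By) = e^{-t} By \qquad \textrm{for any matrix } B.
\label{eq_eigen}
\end{equation}
Because $V$ is convex, the Bakry--\'Emery Ricci tensor is at least one half of the metric; see \cite{Kolesnikov, lc_moment}.
We use this through the standard derivative formula (e.g., \cite[Section 2.2]{Wang}). Let $(x_t)$ be the diffusion with generator $L$ started at $x$. There are random linear maps $W_t$ from
the tangent space at $x$ to the tangent space at $x_t$, such that for any bounded $C^1$ function $F$ with bounded gradient,
\begin{equation}
d (P_t F)(x) = \EE \left[ dF(x_t) \circ W_t \right], \qquad \| W_t \|_{op} \leq e^{-t/2}.
\label{eq_derivative}
\end{equation}

\medskip Finally, we recall a consequence of Borell's lemma (e.g., \cite[Theorem 2.4.6]{BGVV}). There is $C_0 \geq 1$ such that any real log-concave random variable $Z$ satisfies
\begin{equation}
\| Z \|_q \leq C_0 \frac{q}{p} \| Z \|_p \qquad \qquad (q \geq p \geq 1).
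\label{eq_borell}
\end{equation}

\section{The second-difference calculation}
\label{sec3}

In this section $\mu$ is regular, and we prove Theorem \ref{thm2}. For a positive-definite $n \times n$ matrix $A$ put
$$ \Delta(A) = \tr A - n - \log \det A \geq 0. $$

\begin{lemma}
For any positive-definite matrices $A_+$ and $A_-$,
$$ \tr \left[ (A_+ - A_-) (A_+ + A_-)^{-1} (A_+ - A_-) \right] \leq 2 \left[ \Delta(A_+) + \Delta(A_-) \right]. $$
\label{lem_matrix}
\end{lemma}

\begin{proof}
Let $M = (A_+ + A_-)/2$ and $E = (A_+ - A_-)/2$. The harmonic mean of $A_+$ and $A_-$ is the positive-definite matrix
$$ N = A_+ M^{-1} A_- = (M + E) M^{-1} (M - E) = M - E M^{-1} E. $$
Hence the left-hand side of the lemma equals $2 \tr (M - N)$. Since $\det M \det N = \det A_+ \det A_-$,
$$ \Delta(A_+) + \Delta(A_-) = \Delta(M) + \Delta(N) + \tr (M - N) \geq \tr(M - N). \qedhere $$
\end{proof}

The function $S$ from (\ref{eq_S}) is non-negative. It is even and convex in $w$, and it vanishes at $w = 0$. For functions of two variables, $L$ and $D_i$ act on $x$ with the second variable frozen.

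\begin{lemma}
The function $Q = LS + S$ is non-negative, and for any $\beta_1, \ldots, \beta_n \in \RR^n$,
\begin{equation}
\Big( \sum_{i=1}^n D_i \partial_w S \cdot \beta_i \Big)^2 \leq 2 Q \sum_{i=1}^n \partial_w^2 S (\beta_i, \beta_i).
\label{eq_curv_S}
\end{equation}
\label{lem_S}
\end{lemma}

\begin{proof}
Put $y_{\pm} = \nabla \psi(x \pm w)$, $H_{\pm} = H(x \pm w)$ and $A_{\pm} = H^{-1/2} H_{\pm} H^{-1/2}$. Let $U_{\pm} = \psi(x \pm w) - \psi(x)$, so that $S = U_+ + U_-$.
By (\ref{eq_MA}) and the definition of $L$,
$$ U_{\pm} = V(y_{\pm}) - V(y) - \log \det A_{\pm}, \qquad L U_{\pm} = \tr A_{\pm} - n - \langle \nabla V(y), y_{\pm} - y \rangle. $$
We add these two identities and use the convexity of $V$. This gives $L U_{\pm} + U_{\pm} \geq \Delta(A_{\pm})$, and therefore
$$ Q \geq \Delta(A_+) + \Delta(A_-) \geq 0. $$
Next, $\partial_w S = y_+ - y_-$, so that
$$ \partial_w^2 S = H^{1/2} (A_+ + A_-) H^{1/2}, \qquad D_i \partial_w S = H^{1/2} (A_+ - A_-) e_i. $$
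By the Cauchy--Schwarz inequality for the form $\partial_w^2 S$, the estimate (\ref{eq_curv_S}) holds with $2Q$ replaced by the trace in Lemma \ref{lem_matrix}. That trace is at most $2Q$.
\end{proof}

It is essential here that the difference is symmetric. For the one-sided difference $U_+ - \langle y, w \rangle$, the corresponding trace is $\tr (A_+ + A_+^{-1} - 2\,\id)$,
which is not controlled by $\Delta(A_+)$.

\medskip Fix $p \geq 2$. For $z = (v, \phi) \in \RR^n \times [1, \infty)$ we define
$$ \Xi(x, z) = \phi^p \left[ p + S \left( x, \frac{v}{\phi} \right) \right]^{2p}. $$
The scalar variable $\phi$ is needed because $S(x, w)$ may grow exponentially in $w$, while our vector fields are unbounded.

\begin{lemma}
The function $\Xi$ is convex in $z$, it satisfies $L \Xi + 2p \, \Xi \geq 0$, and for any $\beta_1, \ldots, \beta_n \in \RR^{n+1}$,
\begin{equation}
\Big( \sum_{i=1}^n D_i \partial_z \Xi \cdot \beta_i \Big)^2 \leq 3 \, (L \Xi + 2p \, \Xi) \sum_{i=1}^n \partial_z^2 \Xi (\beta_i, \beta_i).
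\label{eq_curv}
\end{equation}
\label{lem_Xi}
\end{lemma}

\begin{proof}
Write $w = v / \phi$ and $T = p + S(x, w)$. For $\beta_i = (\dot{v}_i, \dot{\phi}_i)$ put $a_i = \dot{\phi}_i / \phi$ and $\dot{w}_i = \dot{v}_i / \phi - a_i w$.
When $z$ moves along the line in direction $\beta_i$, the first two derivatives of $w$ are $\dot{w}_i$ and $-2 a_i \dot{w}_i$. Set
$$ b_i = \frac{\partial_w S \cdot \dot{w}_i}{T}, \qquad c_i = \frac{\partial_w^2 S (\dot{w}_i, \dot{w}_i)}{T}, \qquad
d_i = \frac{D_i S}{T}, \qquad g_i = \frac{D_i \partial_w S \cdot \dot{w}_i}{T}. $$
Along this line, the first two derivatives of $\log \Xi = p \log \phi + 2p \log T$ are $p (a_i + 2 b_i)$ and $-p a_i^2 + 2p (c_i - 2 a_i b_i - b_i^2)$. It follows that
\begin{align*}
\partial_z^2 \Xi (\beta_i, \beta_i) & = \left[ p (p-1) (a_i + 2 b_i)^2 + 2p \, b_i^2 + 2p \, c_i \right] \Xi, \\
D_i \partial_z \Xi \cdot \beta_i & = \left[ 2 p^2 (a_i + 2 b_i) d_i - 2p \, b_i d_i + 2p \, g_i \right] \Xi.
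\end{align*}
The first line proves convexity. By Lemma \ref{lem_S} we have $(\sum_i g_i)^2 \leq 2 (Q/T) \sum_i c_i$. We now apply the Cauchy--Schwarz inequality, matching the three terms of
the second line with the three terms of the first. With $|d|^2 = \sum_i d_i^2$, this gives
$$ \Big( \sum_i D_i \partial_z \Xi \cdot \beta_i \Big)^2 \leq
\left[ \left( \frac{4 p^3}{p-1} + 2p \right) |d|^2 + 4p \frac{Q}{T} \right] \Xi \sum_i \partial_z^2 \Xi (\beta_i, \beta_i). $$
On the other hand, since $LS = Q - S$ and $S \leq T$, the chain rule yields
$$ L \Xi + 2p \, \Xi \geq \left[ 2p (2p - 1) |d|^2 + 2p \frac{Q}{T} \right] \Xi \geq 0. $$
For $p \geq 2$ we have $4 p^3 / (p-1) + 2p \leq 9 p^2 \leq 3 \cdot 2p (2p-1)$, and (\ref{eq_curv}) follows.
\end{proof}

We now run the heat flow in the variable $x$, and set $\Xi_s(\cdot, z) = P_s [ \Xi(\cdot, z) ]$. The function $\Xi_s$ is still convex in $z$, and the curvature condition improves with time.

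\begin{lemma}
For any $s > 0$ we have $L \Xi_s + 2p \, \Xi_s \geq 0$, and for any $\beta_1, \ldots, \beta_n \in \RR^{n+1}$,
$$ \Big( \sum_{i=1}^n D_i \partial_z \Xi_s \cdot \beta_i \Big)^2 \leq 3 e^{-s} \, (L \Xi_s + 2p \, \Xi_s) \sum_{i=1}^n \partial_z^2 \Xi_s (\beta_i, \beta_i). $$
\label{lem_flow}
\end{lemma}

\begin{proof}
Fix $x$ and $z$, and abbreviate $R = L \Xi + 2p \, \Xi$ and $G = \partial_z^2 \Xi$. Then $P_s R = L \Xi_s + 2p \, \Xi_s$ and $P_s G = \partial_z^2 \Xi_s$.
Let $\beta$ be the matrix with columns $\beta_i$, and write $W_s$ as a matrix with respect to our orthonormal frames. By (\ref{eq_derivative}),
$$ \sum_i D_i \partial_z \Xi_s(x, z) \cdot \beta_i = \EE \sum_j D_j \partial_z \Xi(x_s, z) \cdot \tilde{\beta}_j, $$
where $\tilde{\beta}_j$ are the columns of $\tilde{\beta} = \beta W_s^*$. Note that $\tilde{\beta} \tilde{\beta}^* \leq e^{-s} \beta \beta^*$.
By Lemma \ref{lem_Xi}, the absolute value of the right-hand side is at most
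$$ \EE \sqrt{ 3 e^{-s} R(x_s) \, \tr \left[ G(x_s) \beta \beta^* \right] } \leq \sqrt{ 3 e^{-s} \, P_s R(x) \, \tr \left[ P_s G(x) \beta \beta^* \right] }. \qedhere $$
\end{proof}

The next lemma is the heart of the argument. We smooth the weight $\Xi$, and at the same time we undo the smoothing of the field on which it is evaluated.
The factor $e^{-s}$ in Lemma \ref{lem_flow} allows us to trade an infinite amount of the former for a unit amount of the latter.

\begin{lemma}
Let $z_0 = (v, \phi)$ be as in Theorem \ref{thm2}, and put $z_t = P_t z_0$. Then,
$$ \int_{\RR^n} \Xi(x, z_1(x)) \, d\nu(x) \leq e^{6p} \int_{\RR^n} \int_{\RR^n} \Xi(x', z_0(x)) \, d\nu(x') \, d\nu(x). $$
\label{lem_mono}
\end{lemma}

\begin{proof}
The differentiations, integrations by parts and limits below are justified in Appendix \ref{sec_app}. For $s \geq 0$ let
$$ t = t(s) = e^{-s/2}, \qquad \eta = -t'(s) = \frac{1}{2} e^{-s/2}, \qquad \Theta(s) = \int_{\RR^n} \Xi_s(x, z_t(x)) \, d\nu(x). $$
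The two sides of the lemma are $\Theta(0)$ and $e^{6p} \lim_{s \to \infty} \Theta(s)$. With all derivatives of $\Xi_s$ evaluated at $(x, z_t(x))$, define
$$ \mathcal{C} = \int_{\RR^n} \sum_i D_i \partial_z \Xi_s \cdot D_i z_t \, d\nu, \qquad
\mathcal{D} = \int_{\RR^n} \sum_i \partial_z^2 \Xi_s (D_i z_t, D_i z_t) \, d\nu \geq 0. $$
Integration by parts gives
\begin{equation}
\int_{\RR^n} (L \Xi_s)(x, z_t(x)) \, d\nu = -\mathcal{C}, \qquad \int_{\RR^n} \partial_z \Xi_s \cdot L z_t \, d\nu = -\mathcal{C} - \mathcal{D}.
\label{eq_parts}
\end{equation}
Therefore,
$$ \Theta'(s) = -(1 - \eta) \, \mathcal{C} + \eta \, \mathcal{D}. $$
If $\mathcal{C} \leq 0$ then $\Theta'(s) \geq 0$. Suppose that $\mathcal{C} > 0$. We apply Lemma \ref{lem_flow} with $\beta_i = D_i z_t$ and integrate.
By the Cauchy--Schwarz inequality and the first identity in (\ref{eq_parts}),
$$ \mathcal{C}^2 \leq 3 e^{-s} \left( 2p \, \Theta - \mathcal{C} \right) \mathcal{D} \leq 6p \, e^{-s} \, \Theta \, \mathcal{D}. $$
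Hence $\mathcal{C} \leq \eta \mathcal{D} + 6p \, e^{-s} \Theta / (4 \eta) = \eta \mathcal{D} + 3p \, e^{-s/2} \Theta$. In both cases,
$$ \Theta'(s) \geq -3p \, e^{-s/2} \, \Theta(s). $$
The lemma follows by integrating $(\log \Theta)'$ over $(0, \infty)$.
\end{proof}

It remains to estimate $S(\cdot, w)$ for a constant vector $w$. Put $c_0 = 1/(4 e C_0)$, with $C_0$ from (\ref{eq_borell}).

\begin{lemma}
If $w \in \RR^n$ satisfies $\| \langle w, X \rangle \|_p \leq c_0 p$, then
$$ \int_{\RR^n} \left[ p + S(x, w) \right]^{2p} d\nu(x) \leq (4p)^{2p}. $$
\label{lem_constant}
\end{lemma}

\begin{proof}
Let $Z = 2 \langle w, X \rangle$. Then $\| Z \|_k \leq p/2$ for $k \leq p$, while $\| Z \|_k \leq k/(2e)$ for $k > p$ by (\ref{eq_borell}). Thus
$$ \EE e^{|Z|} \leq e^{p/2} + \sum_{k > p} \frac{(k/(2e))^k}{k!} \leq e^{p/2} + 1 \leq e^p. $$
We translate the variable of integration by $w$ and use the convexity of $\psi$:
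$$ \int_{\RR^n} e^{\psi(x + w) - \psi(x)} d\nu = \int_{\RR^n} e^{2 [\psi(x) - \psi(x - w)]} d\nu \leq \int_{\RR^n} e^{2 \langle \nabla \psi, w \rangle} d\nu = \EE e^Z \leq e^p. $$
The same holds for $-w$. By the Cauchy--Schwarz inequality, $\int e^{S(x,w)/2} d\nu \leq e^p$. We conclude by applying the inequality $T^{2p} \leq (4p/e)^{2p} e^{T/2}$ to $T = p + S(x,w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The integral in the theorem is the left-hand side of Lemma \ref{lem_mono}. For each $x$, the vector $w = v(y) / \phi(y)$ satisfies the assumption of Lemma \ref{lem_constant}.
Hence the inner integral on the right-hand side of Lemma \ref{lem_mono} is at most $(4p)^{2p} \phi(y)^p$.
\end{proof}

\begin{example}
The smoothing in Theorem \ref{thm2} cannot be omitted. For independent, centered, standard exponentials (a limit of regular measures) we have $\psi(x) = \sum_i (e^{x_i} - x_i)$, and
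$$ S(x, w) = 2 \sum_{i=1}^n e^{x_i} (\cosh w_i - 1). $$
Under $\nu$, the variables $e^{x_i}$ are independent standard exponentials. Take $p = 2$, and let $v(y) = c_0 e_i$, where $i$ is the index of the largest coordinate of $y$.
Then $S(x, v)$ typically has order $\log n$. Thus a proof of (\ref{eq_LW}) for general $f$ must treat the rapidly oscillating part of $\nabla f$ by other means.
\label{ex1}
\end{example}

\section{Proofs of the main results}
\label{sec4}

To pass from Theorem \ref{thm2} to concentration, we couple an arbitrary set with the whole measure. The coupling is the Brenier map from the $x$-space to the $y$-space,
and we need to control both its cost and the law of its Euclidean midpoint.

\begin{lemma}
Let $\mu$ be regular, and let $A \subseteq \RR^n$ be a Borel set with $\mu(A) > 0$. There are random vectors $Y_0$ and $Y_1$, such that $Y_0$ has law $\mu$ and $Y_1 \in A$ almost surely,
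with the following properties. Put $Y = (Y_0 + Y_1)/2$ and $J = \vphi(Y_0) + \vphi(Y_1) - 2 \vphi(Y) \geq 0$.
\begin{enumerate}
\item[(i)] $\PP(Y \in E) \leq \mu(E) / \sqrt{\mu(A)}$ for any Borel set $E \subseteq \RR^n$.
\item[(ii)] $\EE J \leq -\log \mu(A)$.
\item[(iii)] $\langle w, Y_1 - Y_0 \rangle \leq S(\nabla \vphi(Y), w) + J$ for all $w \in \RR^n$.
\end{enumerate}
\label{lem_coupling}
\end{lemma}

\begin{proof}
Let $\xi$ have law $\nu$ conditioned on $\tilde{A} = (\nabla \psi)^{-1}(A)$. By Brenier's theorem \cite{Brenier}, there is a lower semi-continuous convex function $\chi$ such that $\nabla \chi(\xi)$ has law $\mu$.
Set $Y_0 = \nabla \chi(\xi)$ and $Y_1 = \nabla \psi(\xi)$. Then $Y = \nabla u(\xi)$ for the convex function $u = (\chi + \psi)/2$.

\medskip We use two facts from McCann \cite[Section 4]{McCann}, in which Hessians are understood in the sense of Alexandrov. First, the change of variables formula
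$e^{-\psi} / \mu(A) = e^{-V(\nabla \chi)} \det \nabla^2 \chi$ holds almost everywhere in $\tilde{A}$. Second, $\int g(\nabla u) \det \nabla^2 u \leq \int g$ for any Borel function $g \geq 0$,
where the left integral is over the domain of $u$. We take the geometric mean of the first fact and of (\ref{eq_MA}), and use the concavity of $-V$ and of $\log \det$. Almost everywhere in $\tilde{A}$,
$$ \frac{e^{-\psi}}{\sqrt{\mu(A)}} = \sqrt{ e^{-V(\nabla \chi)} \det \nabla^2 \chi \cdot e^{-V(\nabla \psi)} \det \nabla^2 \psi } \leq e^{-V(\nabla u)} \det \nabla^2 u. $$
Integrating over $\tilde{A} \cap \{ \nabla u \in E \}$ and using the second fact, we obtain (i).

\medskip Since $\xi = \nabla \vphi(Y_1)$, convexity gives $\vphi(Y) \geq \vphi(Y_1) + \langle \xi, Y_0 - Y_1 \rangle / 2$. We also have
$\langle \xi, Y_1 \rangle = \psi(\xi) + \vphi(Y_1)$ and $\langle \xi, Y_0 \rangle = \chi(\xi) + \chi^*(Y_0)$. Consequently,
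$$ J \leq \vphi(Y_0) - \vphi(Y_1) - \langle \xi, Y_0 - Y_1 \rangle = (\psi - \chi)(\xi) - (\chi^* - \vphi)(Y_0). $$
The variables $\chi(\xi)$ and $\chi^*(Y_0)$ are integrable, since each is bounded below by an affine function and their sum is $\langle \xi, Y_0 \rangle$.
In particular $\chi^*$ is finite everywhere, so $0 < \int e^{-\chi} < \infty$. By Jensen's inequality and (\ref{eq_variational}),
$$ \EE (\psi - \chi)(\xi) \leq \log \frac{\int e^{-\chi}}{\mu(A)} \leq \EE (\chi^* - \vphi)(Y_0) - \log \mu(A), $$
which proves (ii). Finally, let $x = \nabla \vphi(Y)$. Add the two Young inequalities
$$ \langle x + w, Y_1 \rangle \leq \psi(x + w) + \vphi(Y_1), \qquad \langle x - w, Y_0 \rangle \leq \psi(x - w) + \vphi(Y_0), $$
and subtract the equality $2 \langle x, Y \rangle = 2 \psi(x) + 2 \vphi(Y)$. The result is (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Write $f(y) = \langle By, y \rangle$ and $N_p = \| \langle BX, X' \rangle \|_p$. Assume first that $\mu$ is regular and $B \neq 0$, and let $m$ be a median of $f(X)$. We claim that
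\begin{equation}
\PP \left( |f(X) - m| > C_1 N_p \right) \leq 2 e^{-p} \qquad \qquad (p \geq 2).
\label{eq_tail}
\end{equation}
By homogeneity we may assume that $N_p = c_0 p$. The function
$$ \phi_0(y) = 1 + \frac{\| \langle By, X \rangle \|_p}{c_0 p} $$
is convex and Lipschitz, and its $L^p(\mu)$-norm is at most $2$. Convolving it with a narrow, even mollifier gives a smooth function $\phi$, with bounded first and second derivatives,
such that $\phi_0 \leq \phi \leq \phi_0 + 1$. We apply Theorem \ref{thm2} to $v(y) = By$ and $\phi$. By (\ref{eq_eigen}) we have $v_1 = By/e$. Moreover, $\phi_1 \geq 1$, and both $\phi$ and $\phi_1$
have $L^p$-norm at most $3$. By Markov's inequality, outside a set of measure at most $2 e^{-2p}$,
$$ \phi_1 \leq 3 e^2 \qquad \textrm{and} \qquad S \left( x, \frac{By}{e \phi_1} \right) \leq 4 \sqrt{3} \, e^4 p \leq 400 p. $$
The function $S(x, \cdot)$ is non-decreasing along rays from the origin. Hence, with $c_1 = 1/(3 e^3)$, the set
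$$ E = \left\{ y \in \RR^n \, ; \, S(\nabla \vphi(y), c_1 By) > 400 p \right\} $$
satisfies $\mu(E) \leq 2 e^{-2p}$.

\medskip Let $A = \{ f > m + 816 p / c_1 \}$, and suppose that $\mu(A) \geq e^{-p}$. For the coupling from Lemma \ref{lem_coupling},
$$ \PP(Y \in E) \leq 2 e^{-3p/2} < \frac{1}{8}, \qquad \PP(J > 8p) \leq \frac{1}{8}, \qquad \PP(f(Y_0) > m) \leq \frac{1}{2}. $$
With positive probability none of these three events occurs. Since $f$ is a quadratic form, its increment is determined by its gradient at the midpoint. By Lemma \ref{lem_coupling}(iii), we then have
$$ f(Y_1) - f(Y_0) = \frac{2}{c_1} \langle c_1 BY, Y_1 - Y_0 \rangle \leq \frac{2}{c_1} (400 p + 8p). $$
This contradicts $Y_1 \in A$. Thus $\mu(A) < e^{-p}$. The same argument applies to $-B$, and (\ref{eq_tail}) follows with $C_1 = 816 / (c_0 c_1)$.

\medskip Applying (\ref{eq_borell}) in each of the two variables, we see that $N_{tp} \leq C_0^2 t^2 N_p$ for $t \geq 1$. Hence (\ref{eq_tail}), with $tp$ in place of $p$, gives
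$$ \PP \left( |f(X) - m| > C_1 C_0^2 \, t^2 N_p \right) \leq 2 e^{-tp} \qquad \qquad (t \geq 1). $$
Integrating this tail bound, we obtain $\| f(X) - \EE f(X) \|_p \leq 2 \| f(X) - m \|_p \leq C N_p$ for $p \geq 2$. The range $1 \leq p < 2$ follows from the case $p = 2$, because $N_2 \leq 4 C_0^2 N_p$.

\medskip Now let $X$ be an arbitrary centered, log-concave random vector. Convolve its law with a Gaussian of covariance $\delta \, \id$, multiply the density by $e^{-\delta |y|^2/2}$, normalize, and translate the barycenter to the origin.
The potential of the resulting measure is smooth, and its Hessian lies between $\delta \, \id$ and $(\delta + \delta^{-1}) \id$. This measure is therefore a linear image of a regular one.
The inequality of the theorem is invariant under invertible linear maps, so it holds for this measure.
As $\delta \to 0$ these measures converge weakly to the law of $X$, with uniformly bounded moments of each order. Both sides of the inequality pass to the limit.

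\medskip It remains to prove (\ref{eq_poly}). If $f(y) = \langle By, y \rangle + \langle b, y \rangle + a$ with $B$ symmetric, then
$\langle \nabla f(X), X' \rangle = 2 \langle BX, X' \rangle + \langle b, X' \rangle$. The second summand is the conditional expectation of the sum given $X'$.
Hence both $\| \langle b, X \rangle \|_p$ and $N_p$ are at most $\| \langle \nabla f(X), X' \rangle \|_p$, and (\ref{eq_poly}) follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $g(y) = \langle By, y \rangle - \EE \langle BX, X \rangle$. Then,
$$ \langle BZ, Z \rangle - \EE \langle BZ, Z \rangle = g(X) + g(X') - 2 \langle BX, X' \rangle. $$
The upper bound follows from Theorem \ref{thm1}. For the lower bound, note that $g(X)$ and $g(X')$ are the conditional expectations of the left-hand side given $X$ and given $X'$, respectively.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
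Put $r = (\EE |X|^2)^{1/2}$ and $d = \| \, |X| - r \|_p$, and let $a = C \sigma_p(X)$ with $C$ from Theorem \ref{thm1}. We may assume that $r > 0$. By that theorem with $B = \id$,
$$ \left\| \, |X|^2 - r^2 \right\|_p \leq C \| \langle X, X' \rangle \|_p \leq a \, \big\| \, |X| \, \big\|_p \leq a (r + d). $$
For $t \geq 0$, both $r |t - r|$ and $|t - r|^2$ are at most $|t^2 - r^2|$. Hence $rd \leq a(r + d)$ and $d^2 \leq a (r + d)$. The first inequality gives $d \leq 2a$ when $d \leq r$, and the second gives
$d \leq 2a$ when $d \geq r$. This proves (\ref{eq_paouris}).

\medskip If $X$ is isotropic, we apply (\ref{eq_paouris}) to the log-concave vector $BX$ and obtain
$$ \| \langle BX, X' \rangle \|_p \leq \sigma_p(X) \, \big\| \, |BX| \, \big\|_p \leq \sigma_p(X) \left( \| B \|_{HS} + C \sigma_p(X) \| B \|_{op} \right). $$
Now (\ref{eq_HW}) follows from Theorem \ref{thm1}.
\end{proof}

\appendix
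\section{Justifying the calculation along the heat flow}
\label{sec_app}

We verify the analytic steps in Lemmas \ref{lem_flow} and \ref{lem_mono}. In this appendix only, the constants $K$ and $k$ may depend on $\mu, n, p$ and $z_0$.
By (\ref{eq_H}), Riemannian and Euclidean lengths are comparable, and $\nu$ has moments of all orders.

\medskip {\it Bounds on the weight.} By (\ref{eq_H}) and the formulae in the proof of Lemma \ref{lem_S},
$$ S \leq K |w|^2, \qquad |\nabla_x S| + |\partial_w S| \leq K |w|, \qquad |\nabla_x \partial_w S| + |\partial_w^2 S| \leq K. $$
Since $\nabla V$ is Lipschitz, also $|LS| \leq K (1 + |x|)(1 + |w|)$. As $\phi \geq 1$, it follows that
\begin{equation}
\Xi + |\nabla_x \Xi| + |\partial_z \Xi| + |\nabla_x \partial_z \Xi| + |\partial_z^2 \Xi| + \frac{|L \Xi|}{1 + |x|} \leq K (1 + |z|)^k.
\label{eq_growth}
\end{equation}
In particular, (\ref{eq_derivative}) applies to the entries of $\partial_z \Xi(\cdot, z)$, and derivatives in $z$ of order at most two commute with $P_s$.
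On a complete weighted manifold, $L$ is essentially self-adjoint on smooth, compactly supported functions. Hence $\Xi(\cdot, z)$ belongs to its domain, and $\partial_s \Xi_s = L \Xi_s = P_s L \Xi$.

\medskip By (\ref{eq_derivative}) and approximation, $P_s$ maps a Lipschitz function to a Lipschitz function with the same mean, and it contracts the Riemannian Lipschitz constant by $e^{-s/2}$.
In particular, $P_s (1 + |x|) \leq K (1 + |x|)$. Therefore (\ref{eq_growth}) holds for $\Xi_s$ uniformly in $s$, and
\begin{equation}
\left| \Xi_s(x, z) - \int_{\RR^n} \Xi(x', z) \, d\nu(x') \right| \leq K e^{-s/2} (1 + |x|) (1 + |z|)^k.
\label{eq_limit}
\end{equation}
For $s > 0$, interior parabolic estimates show that $\nabla_x \Xi_s$ and $\partial_z \Xi_s$ are continuously differentiable in $(x, z)$.

\medskip {\it Bounds on the field.} The map $z_0$ has bounded first and second derivatives in $y$. Thus it is Lipschitz, and $L z_0$ grows at most linearly. Consequently, uniformly in $t \in [0,1]$,
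$$ |\nabla z_t| \leq K, \qquad |z_t| + |L z_t| \leq K (1 + |x|), $$
and $\partial_t z_t = L z_t$. The last coordinate of $z_t$ is at least one.

\medskip {\it Conclusion.} By these bounds, every integrand in the proof of Lemma \ref{lem_mono} is dominated by a fixed power of $1 + |x|$, up to a constant factor.
This justifies the differentiation of $\Theta$ and its continuity at $s = 0$. Together with (\ref{eq_limit}), it also identifies the limit of $\Theta$ at infinity.

\medskip For (\ref{eq_parts}), consider the two vector fields whose components in our orthonormal frame are
$$ (D_i \Xi_s)(x, z_t(x)) \qquad \textrm{and} \qquad \partial_z \Xi_s(x, z_t(x)) \cdot D_i z_t(x). $$
Their weighted divergences are, respectively,
$$ L \Xi_s + \sum_i D_i \partial_z \Xi_s \cdot D_i z_t \qquad \textrm{and} \qquad
\partial_z \Xi_s \cdot L z_t + \sum_i \left[ D_i \partial_z \Xi_s \cdot D_i z_t + \partial_z^2 \Xi_s(D_i z_t, D_i z_t) \right]. $$
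Both fields and both divergences are $\nu$-integrable. Integrate each divergence against $\zeta(x/R)$, where $\zeta$ is smooth, compactly supported and equal to one near the origin.
The result is $O(1/R)$ as $R \to \infty$. Hence both divergences have integral zero, which is (\ref{eq_parts}).

\end{document}
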